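# The Morse index and nullity of Willmore spheres in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every immersed Willmore sphere in $S^n$ satisfies $2\operatorname{Ind}+\operatorname{Nul}=(n-2)\mathcal W/\pi$. We compute the index and the nullity separately for all Willmore spheres in $S^4$, and for all inverted minimal spheres with embedded planar ends in $\mathbb R^n$.

## 1. Introduction

The Willmore energy of a closed immersed surface in $\mathbb R^n$ is $\mathcal W=\frac14\int|\vec H|^2d\mu$. It is Möbius invariant, and in $S^n$ it reads $\int(1+\frac14|\vec H|^2)\,d\mu$. A *Willmore sphere* is a smooth, unbranched immersion $f$ of $S^2$ that is critical for $\mathcal W$.

The Hessian $Q$ of $\mathcal W$ on normal fields is continuous in the Sobolev norm $H^2$. It is represented by a self-adjoint, strongly elliptic operator of order four. We write $\operatorname{Ind}(f)$ for the number of negative eigenvalues of this operator and $\operatorname{Nul}(f)$ for the dimension of its kernel. Throughout, $k=n-2$.

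**Previous results.** By Bryant [Br], a Willmore sphere in $\mathbb R^3$ is the inversion of a complete minimal sphere with $m$ embedded planar ends, and $\mathcal W=4\pi m$.

- Michelat [Mi1, Mi2] proved $\operatorname{Ind}\le m$, and then $\operatorname{Ind}\le m-1$.
- Hirsch and Mäder-Baumdicker [HM] proved $\operatorname{Ind}=m-d$ for $m>1$, where $d\in\{2,3\}$ is the dimension of the span of the normals at the ends. For inverted minimal surfaces in $\mathbb R^n$ they proved $\operatorname{Ind}\le km-k-1$.
- Hirsch, Kusner and Mäder-Baumdicker [HKM] showed that $d=3$, so that $\operatorname{Ind}=m-3$ in $\mathbb R^3$, also for projective planes. For inverted minimal spheres in $\mathbb R^n$, with $m\ge3$ and $n\le 2m$, they proved $\operatorname{Ind}\le km-n$.

To my knowledge these are the best general results. In higher codimension they give only upper bounds, and only for inverted minimal surfaces. For $n\ge5$ there are many other Willmore spheres [MWW, MPW].

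**New results.** The first theorem holds for all Willmore spheres and uses no classification.

**Theorem A.** *Every Willmore sphere $f:S^2\to S^n$, $n\ge3$, satisfies*
$$2\operatorname{Ind}(f)+\operatorname{Nul}(f)=(n-2)\,\frac{\mathcal W(f)}{\pi}.$$

Let $\Sigma$ be the Riemann sphere. A complete minimal sphere in $\mathbb R^n$ with $m\geq2$ embedded planar ends $p_i\in\mathbb C$ has the form
$$X=\operatorname{Re}\Phi,\qquad \Phi=\Phi_0+\sum_{i=1}^m\frac{v_i}{z_i},\qquad z_i=z-p_i,\quad v_i\in\mathbb C^n\setminus\{0\},$$
where $\Phi'\cdot\Phi'=0$ and $d\Phi$ has no zeros on $\Sigma$. The dot product is complex bilinear. Let $\mathcal K$ be the complex vector space of maps
$$F=F_0+\sum_{i=1}^m\Big(\frac{x_i}{z_i^2}+\frac{y_i}{z_i}\Big)v_i,\qquad F_0\in\mathbb C^n,\quad x_i,y_i\in\mathbb C,$$
such that $F'\cdot\Phi'=0$ and $F\wedge d\Phi$ has no residues. It contains the $(n+3)$-dimensional space of *trivial* elements $F_0+\eta\Phi'$, where $\eta\,\partial_z$ is a holomorphic vector field on $\Sigma$. Put
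$$\delta=\dim_{\mathbb C}\mathcal K-n-3\ge0 .$$
Thus $\delta$ is computed from an explicit linear system in the $2m$ unknowns $x_i,y_i$.

**Theorem B.** *The inversion $f$ of such a surface has*
$$\operatorname{Ind}(f)=km-n-2\delta,\qquad \operatorname{Nul}(f)=2km+2n+4\delta .$$

Call an immersed sphere in $S^4$ a *twistor sphere* if it, or its antipodal image, is the Penrose projection of a rational curve in $\mathbb{CP}^3$.

**Theorem C.** *Let $f:S^2\to S^4$ be a Willmore sphere with $\mathcal W(f)=4\pi m$.*

1. *If $f$ is a twistor sphere, then $\operatorname{Ind}(f)=0$ and $\operatorname{Nul}(f)=8m$.*
2. *Otherwise $m\ge4$, $\operatorname{Ind}(f)=2m-4$ and $\operatorname{Nul}(f)=4m+8$.*

*In particular, every stable Willmore sphere in $S^4$ minimises $\mathcal W$ in its regular homotopy class. A non-round Willmore sphere in $S^3$ of energy $4\pi m$ has index $m-3$ and nullity $2m+6$.*

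The stability of twistor spheres and the value $m-3$ were known. For those Willmore spheres in $S^n$, $n\ge5$, that are not inverted minimal surfaces, we determine only the combination in Theorem A.

**Method.** To prove Theorem A, we attach a loop of invertible operators to the associated family of $f$ and compute its winding number twice. Spectral theory gives $2\operatorname{Ind}+\operatorname{Nul}-4k$, and topology gives $k(\mathcal W-4\pi)/\pi$. We borrow the Atiyah–Bott symplectic form [AtB], Lyapunov's inertia argument [OS], and the relation between energy and degree familiar from harmonic spheres in Lie groups (cf. [Va]).

For Theorems B and C, the use of logarithmically growing Jacobi fields comes from [HM, Mi2]. The ramification count in Section 6 extends one in [HM].

## 2. Linearised surface theory

Until §4.3 we assume $n\ge5$. The normal bundle of an immersion $\Sigma\to S^n$ is then stably trivial of rank at least 3, hence trivial. Let $\mathcal X$ be the space of pairs $\varphi=(f,\psi)$, where $f:\Sigma\to S^n$ is a conformal immersion and $\psi=(\psi_1,\dots,\psi_k)$ is a positively oriented orthonormal normal frame. We use the $C^\infty$ topology.

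### 2.1 Structure equations

We recall the formalism of [BPP]. Regard $S^n$ as the projectivised light cone of $\mathbb R^{n+1,1}$. In a holomorphic coordinate $z=x+iy$, let $Y$ be the forward lift of $f$ with $\langle dY,dY\rangle=|dz|^2$. Put $V=\operatorname{span}(Y,Y_x,Y_y,Y_{z\bar z})$. Let $\hat Y\in V$ be the null vector with $\langle Y,\hat Y\rangle=-1$ and $\langle dY,\hat Y\rangle=0$.

The bundle $V^\perp$ is identified with the normal bundle. We use $\psi$ to write its sections as column vectors. Its connection is $D=\partial_z+a$, $\bar D=\partial_{\bar z}+\bar a$, with $a\in\mathfrak{so}(k,\mathbb C)$. There are a function $s$ and a section $\kappa$ of $V^\perp\otimes\mathbb C$ such that, for sections $\nu$ of $V^\perp$,
$$
\begin{aligned}
Y_{zz}&=-\tfrac s2Y+\kappa, & Y_{z\bar z}&=-|\kappa|^2Y+\tfrac12\hat Y,\\
\hat Y_z&=-2|\kappa|^2Y_z-sY_{\bar z}+2\bar D\kappa,\quad & \nu_z&=D\nu+2(\nu\cdot\bar D\kappa)Y-2(\nu\cdot\kappa)Y_{\bar z}.
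\end{aligned}\tag{2.1}
$$
With $u\wedge v=uv^t-vu^t$, the integrability conditions are
$$\tfrac12s_{\bar z}=3\kappa\cdot D\bar\kappa+\bar\kappa\cdot D\kappa,\qquad \operatorname{Im}\big(\bar D^2\kappa+\tfrac{\bar s}2\kappa\big)=0,\qquad[\bar D,D]=2\bar\kappa\wedge\kappa.\tag{2.2}$$
The immersion is Willmore if and only if $\bar D^2\kappa+\frac{\bar s}2\kappa=0$. Its energy is
$$\mathcal W=4\pi+4\|\kappa\|^2,\qquad\|\kappa\|^2=\int_\Sigma|\kappa|^2dx\,dy.\tag{2.3}$$

The expressions $\kappa\,dz^2/|dz|$ and $a\,dz$ do not depend on the coordinate. The difference of the functions $s$ of two immersions is a quadratic differential. Write $h(\varphi)=(\kappa,a)$, and give such pairs the Hermitian product
$$(h_1|h_2)=\int_\Sigma\Big(\kappa_1\cdot\bar\kappa_2+\frac14\sum_{j,l}a_{1,jl}\,\bar a_{2,jl}\Big)dx\,dy .$$

Let $\Theta=(Y,Y_x,Y_y,\hat Y,\psi)$ and $\alpha=\Theta^{-1}d\Theta$. A change of coordinate multiplies $\Theta$ on the right by a matrix independent of $\varphi$. So for a smooth path in $\mathcal X$, the map $\chi=\dot\Theta\Theta^{-1}:\Sigma\to\mathfrak{so}(n+1,1)$ is globally defined, and
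$$\dot\alpha=\Theta^{-1}(d\chi)\Theta.\tag{2.4}$$

**Lemma 2.1.** *For any two smooth paths through a point of $\mathcal X$ we have $\operatorname{Im}(\dot h_1|\dot h_2)=0$. If $\dot h=0$, then $\chi$ is constant.*

*Proof.* Let $\gamma_1,\gamma_2$ be derivatives, or differences, of forms $\alpha$. Let $(\kappa_j,a_j)$ be the corresponding derivatives or differences of $h$.

Since $dY=Y_xdx+Y_ydy$ for every $\varphi$, the $Y$-column of $\gamma_j$ vanishes. By skew-symmetry, so does its $\hat Y$-row. Hence $\operatorname{tr}(\gamma_1\wedge\gamma_2)$ involves only the block of the orthonormal vectors $Y_x,Y_y,\psi$.

In that block the $(Y_x,Y_y)$ entry is zero, the mixed entries are $2\operatorname{Re}(\kappa_jdz)$ and $-2\operatorname{Im}(\kappa_jdz)$, and the normal part is $2\operatorname{Re}(a_jdz)$. Therefore
$$\operatorname{tr}(\gamma_1\wedge\gamma_2)=-16\operatorname{Im}\Big(\kappa_1\cdot\bar\kappa_2+\frac14\sum a_{1,jl}\bar a_{2,jl}\Big)dx\wedge dy.\tag{2.5}$$
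By (2.4) and Stokes' theorem, $\int\operatorname{tr}(\dot\alpha_1\wedge\dot\alpha_2)=\int\operatorname{tr}(d\chi_1\wedge d\chi_2)=0$. This proves the first claim.

If $\dot h=0$, then (2.2) shows that $\dot s\,dz^2$ is holomorphic, hence zero. So $\dot\alpha=0$ and $d\chi=0$. ∎

### 2.2 The derivative of $h$

For a path in $\mathcal X$ write
$$\dot Y=\nu+\xi Y_z+\bar\xi Y_{\bar z}+\sigma Y,\qquad w_{jl}=\langle\dot\psi_l,\psi_j\rangle,$$
with $\nu\in V^\perp$. Then $\nu/|dz|$, $\xi\partial_z$ and $w$ are globally defined. Differentiating $\langle dY,dY\rangle=|dz|^2$ gives
$$\xi_{\bar z}=2\nu\cdot\bar\kappa,\qquad\sigma=-\operatorname{Re}\xi_z.\tag{2.6}$$

Conversely, every smooth triple $(\nu,\xi,w)$ with $\xi_{\bar z}=2\nu\cdot\bar\kappa$ comes from a path in $\mathcal X$, smoothly in any further parameters. To see this, take any path of immersions with the given velocity. Its Beltrami coefficient is $O(t^2)$, so by uniformisation with parameters [AB, ES] it becomes conformal after a reparametrisation $\mathrm{id}+O(t^2)$. Then choose normal frames and rotate them to obtain $w$.

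**Lemma 2.2.** *We have $\dot h=A+B+C$, where*
$$
\begin{aligned}
A&=\big(D^2\nu+\tfrac s2\nu+\xi D\kappa+\tfrac32\xi_z\kappa,\ \ 0\big),\\
B&=\big(\bar\xi\bar D\kappa-\tfrac12\bar\xi_{\bar z}\kappa,\ \ 2(\bar D\nu+\bar\xi\bar\kappa)\wedge\kappa-2\nu\wedge\bar D\kappa\big),\\
C&=\big(-w\kappa,\ \ w_z+[a,w]\big).
\end{aligned}
$$

*Proof.* The components of $\kappa$ are $\langle Y_{zz},\psi_j\rangle$. Their derivative is $(\dot Y_{zz}+\frac s2\dot Y)^\perp-w\kappa$. By (2.1), the four summands of $\dot Y$ contribute
$$D^2\nu+\tfrac s2\nu,\qquad 2\xi_z\kappa+\xi D\kappa,\qquad\bar\xi\bar D\kappa,\qquad\sigma\kappa .$$
With (2.6) this gives $\dot\kappa$.

Next, $a_{jl}=\langle\psi_{l,z},\psi_j\rangle$ gives
$$\dot a_{jl}=(w_z+[a,w])_{jl}+\langle(\psi_{l,z})^V,\dot\psi_j\rangle-\langle(\psi_{j,z})^V,\dot\psi_l\rangle .$$
Insert the last equation of (2.1), together with $\langle Y,\dot\psi_j\rangle=-\nu_j$ and $\langle Y_{\bar z},\dot\psi_j\rangle=-(\bar D\nu+\bar\xi\bar\kappa)_j$. ∎

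The first entry of $B$ is the covariant Lie derivative of $\kappa\,dz^{3/2}d\bar z^{-1/2}$ along $\bar\xi\partial_{\bar z}$. It follows that $A$, $B$ and $C$ are separately independent of the coordinate.

Fix $p_0\in\Sigma$ and a coordinate centred at $p_0$. Define three spaces:

- $\mathcal N$ consists of the real $\nu$ of class $H^4$ whose components satisfy $\nu=\nu_z=\nu_{z\bar z}=0$ at $p_0$.
- $\mathcal G$ consists of the $w:\Sigma\to\mathfrak{so}(k)$ of class $H^3$ with $w(p_0)=0$.
- $\mathcal H$ is the complex space of pairs $(\kappa,a)$ of class $H^2$.

For $\nu\in\mathcal N$, let $\xi$ be the solution of (2.6) with $\xi=\xi_z=\xi_{zz}=0$ at $p_0$. It exists and is unique because $T\Sigma=\mathcal O(2)$. Then $A,B:\mathcal N\to\mathcal H$ and $C:\mathcal G\to\mathcal H$ are bounded real-linear maps, and $B$ is compact. Extend them complex-linearly and set
$$R_\varphi:\mathcal N_{\mathbb C}\oplus\mathcal G_{\mathbb C}\to\mathcal H,\qquad R_\varphi(\nu,w)=A\nu+B\nu+Cw .$$
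This operator depends norm-continuously on $\varphi$. It is a compact perturbation of the fixed operator $R^0(\nu,w)=(\nabla_z\nabla_z\nu,w_z)$, where $\nabla$ comes from the round metric.

**Proposition 2.3.** *$R_\varphi$ is invertible, and $(R_\varphi u|R_\varphi u')$ is real for all $u,u'\in\mathcal N\oplus\mathcal G$.*

*Proof.* The reality follows from Lemma 2.1 by density.

By Riemann–Roch, $\nabla_z$ has index 1 on functions and index 3 on $(1,0)$-forms. Without the conditions at $p_0$, the two blocks of $R^0$ therefore have indices $4k$ and $\dim\mathfrak{so}(k)$. The conditions at $p_0$ have exactly these codimensions. So both blocks of $R^0$ have index zero, and it suffices to prove that $R=R_\varphi$ is injective.

By reality, $\|R(u+iu')\|^2=\|Ru\|^2+\|Ru'\|^2$ for real $u,u'$. So we need only consider a real element $(\nu,w)$ of the kernel. It is smooth by elliptic regularity, and its $\chi$ is constant by Lemma 2.1.

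At $p_0$ we have $\nu=O(|z|^2)$, hence $\xi=O(|z|^3)$ and $\sigma=O(|z|^2)$. Since $\dot Y=\chi Y$ and $\nu_{z\bar z}(p_0)=0$, we obtain
$$\chi Y=\chi Y_x=\chi Y_y=0,\qquad\chi\hat Y\in\mathbb RY\qquad\text{at }p_0 .$$
Skew-symmetry gives $\chi\hat Y=0$. So $\chi$ kills $V_{p_0}$, and it acts on $V_{p_0}^\perp$ by $w(p_0)=0$. Hence $\chi=0$ and $(\nu,w)=0$. ∎

## 3. Index and nullity as a winding number

Let $\mathcal A$ be the set of invertible compact perturbations of $R^0$. The group of invertible operators of the form $1+\text{compact}$ acts simply transitively on $\mathcal A$. By Palais [Pa], this group is homotopy equivalent to $\varinjlim GL(N,\mathbb C)$. So $\mathcal A$ is connected, and loops in $\mathcal A$ have an integer winding number, which extends the winding number of the determinant. It is additive and invariant under free homotopy.

Let $\varphi=(f,\psi)\in\mathcal X$ be Willmore, and let $\lambda=e^{i\theta}$. The data $(s,\lambda\kappa,a)$ again satisfy (2.2), so they define flat forms $\alpha_\lambda$. We have
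$$\beta_\lambda:=\Theta(\alpha_\lambda-\alpha)\Theta^{-1}=(\lambda-1)\omega^{1,0}+(\bar\lambda-1)\omega^{0,1},$$
where $\omega$ is the off-diagonal part of $d$ with respect to $V\oplus V^\perp$. Thus $\beta_\lambda$ is a global flat form.

Since $\Sigma$ is simply connected, we can solve $g_\lambda^{-1}dg_\lambda=\beta_\lambda$ with $g_\lambda(p_0)=1$. Then $g_\lambda\Theta$ is the frame of some $\varphi_\lambda\in\mathcal X$ with data $(s,\lambda\kappa,a)$. This *associated family* is a smooth loop in $\mathcal X$ with $\varphi_1=\varphi$.

**Proposition 3.1.** *The loop $\lambda\mapsto R_{\varphi_\lambda}$ has winding number $2\operatorname{Ind}(f)+\operatorname{Nul}(f)-4k$.*

*Proof.* Let $A,B,C,R$ be the operators at $\varphi$, and put $\rho_\lambda(\kappa,a)=(\lambda\kappa,a)$. Replacing $\kappa$ by $\lambda\kappa$ replaces $\xi$ by $\bar\lambda\xi$. So Lemma 2.2 gives
$$R_{\varphi_\lambda}(\nu,w)=\rho_\lambda\big(\lambda^{-1}A\nu+\lambda B\nu+Cw\big).\tag{3.1}$$

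**Step 1: the Hessian.** Let $\nu\in\mathcal N$ be smooth. Choose a smooth family $\varphi(\theta,t)\in\mathcal X$ with $\varphi(\theta,0)=\varphi_{e^{i\theta}}$, whose $t$-velocity at $t=0$ is given by $\nu$, the normalised $\xi$, and $w=0$.

By Lemma 2.1, $\operatorname{Im}(h_\theta|h_t)=0$ identically. Differentiating in $t$ gives
$$\operatorname{Im}(h_{\theta t}|h_t)+\operatorname{Im}(h_\theta|h_{tt})=0.$$
At $(0,0)$ we have, using (3.1),
$$h_\theta=(i\kappa,0),\qquad h_t=(A+B)\nu,\qquad h_{\theta t}=(i\kappa_t,0)-i(A-B)\nu .$$
Hence
$$\|\kappa_t\|^2+\operatorname{Re}(\kappa|\kappa_{tt})=\operatorname{Re}\big((A-B)\nu\,\big|\,(A+B)\nu\big).\tag{3.2}$$
By (2.3), the left side is $\frac18Q(\nu,\nu)$. Put $q=\frac18Q|_{\mathcal N}$.

Consider the constant $\chi\in\mathfrak{so}(n+1,1)$ that exchange $V_{p_0}$ and $V_{p_0}^\perp$. They form a space of dimension $4k$. Their normal fields $\nu_j=\langle\chi Y,\psi_j\rangle$ lie in $\ker Q$. The jet $(\nu,\nu_x,\nu_y,\nu_{z\bar z})(p_0)$ depends on $(\chi Y,\chi Y_x,\chi Y_y,\chi Y_{z\bar z})(p_0)$ by a unipotent triangular map. So these fields form a complement of $\mathcal N$, and
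$$\operatorname{Ind}q=\operatorname{Ind}(f),\qquad\operatorname{Nul}q=\operatorname{Nul}(f)-4k.\tag{3.3}$$

**Step 2: a Lyapunov identity.** Let $\Lambda=R(\mathcal N\oplus\mathcal G)$. By Proposition 2.3, $\mathcal H=\Lambda\oplus i\Lambda$ and $(\cdot|\cdot)$ is real on $\Lambda$. Write
$$A+B=P,\qquad A-B=S+iT,$$
with real-linear maps $P,S,T:\mathcal N\to\Lambda$. The bracket in (3.1) equals
$$(\cos\theta\,P\nu+\sin\theta\,T\nu+Cw)-i\sin\theta\,S\nu .$$
The map $\rho_\lambda$ preserves $(\cdot|\cdot)$. So for $\sin\theta\neq0$, the reality statement of Proposition 2.3 at $\varphi_\lambda$ says that
$$(\cos\theta\,P\nu+\sin\theta\,T\nu+Cw\,|\,S\nu')$$
is symmetric under $(\nu,w)\leftrightarrow(\nu',w')$. Therefore $(Cw|S\nu')=0$, and the forms $(P\nu|S\nu')$ and $(T\nu|S\nu')$ are symmetric. By (3.2), the first of these is $q$.

Extend $P,S,T$ complex-linearly, and extend $q$ to a Hermitian form. Let $\operatorname{pr}:\mathcal H\to\mathcal N_{\mathbb C}$ be the first component of $R^{-1}$. Then
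$$q(\operatorname{pr}v,\nu')=(v|S\nu')\qquad(v\in\mathcal H,\ \nu'\in\mathcal N_{\mathbb C}).\tag{3.4}$$
In particular $K:=\ker q$ equals $\ker S$. Define
$$b=\operatorname{pr}B,\qquad Z=1-2b=\operatorname{pr}S+i\operatorname{pr}T.$$
The operator $b$ is compact. Since $(T\nu|S\nu)$ is real, (3.4) gives
$$\operatorname{Re}q(Z\nu,\nu)=\|S\nu\|^2.\tag{3.5}$$
For $\nu\in K$ we have $Z\nu=i\operatorname{pr}T\nu$ and $q(\operatorname{pr}T\nu,\nu')=(S\nu|T\nu')=0$. So $K$ is $Z$-invariant, and $Z|_K$ is $i$ times a real operator.

**Step 3: the winding number.** Put $M_\zeta(\nu,w)=A\nu+\zeta B\nu+Cw$ and $\tilde\rho_\mu(\nu,w)=(\mu\nu,w)$. By (3.1),
$$M_{\lambda^2}=\rho_\lambda^{-1}R_{\varphi_\lambda}\tilde\rho_\lambda .$$
The formula $U\mapsto\rho_\mu^{-1}U\tilde\rho_\mu$ defines a circle action on $\mathcal A$. It has a fixed point, because $R^0$ has an invertible block-diagonal perturbation of finite rank. Since $\mathcal A$ is connected, every orbit is null-homotopic. Hence $\lambda\mapsto R_{\varphi_\lambda}$ has twice the winding number of $\zeta\mapsto M_\zeta$, $|\zeta|=1$.

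The operator $R^{-1}M_\zeta$ is block triangular, with diagonal blocks $1+(\zeta-1)b$ and $1$. It is invertible for $|\zeta|=1$, so $b$ has no eigenvalue of real part $\frac12$. Equivalently, $Z$ has no spectrum on $i\mathbb R$.

Let $\mathcal N_{\mathbb C}=\mathcal N^-\oplus\mathcal N^+$ be the spectral splitting of $Z$ for the left and right half-planes. Then $N=\dim\mathcal N^-$ is finite. On $\mathcal N^+$, replacing $b$ by $tb$ with $t\in[0,1]$ contracts the loop $1+(\zeta-1)b$. On $\mathcal N^-$, its determinant has $N$ zeros in the unit disc. So the winding number of $R_{\varphi_\lambda}$ is $2N$.

**Step 4: inertia.** By (3.5), $\frac d{dt}q(e^{tZ}\nu,e^{tZ}\nu)=2\|Se^{tZ}\nu\|^2$. Integrating gives
$$q(\nu,\nu)=-2\int_0^\infty\|Se^{tZ}\nu\|^2dt\quad\text{on }\mathcal N^-,\qquad q(\nu,\nu)=2\int_{-\infty}^0\|Se^{tZ}\nu\|^2dt\quad\text{on }\mathcal N^+ .$$
So $q$ is negative definite on any complement of $K\cap\mathcal N^-$ in $\mathcal N^-$, and it is nonnegative on $\mathcal N^++K$. Therefore
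$$\operatorname{Ind}q=N-\dim(K\cap\mathcal N^-).$$
Since $Z|_K$ is $i$ times a real operator, its eigenvalues are symmetric about the imaginary axis. None lies on that axis, so $\dim(K\cap\mathcal N^-)=\frac12\dim K$. Thus $2N=2\operatorname{Ind}q+\operatorname{Nul}q$, and (3.3) completes the proof. ∎

## 4. Proof of Theorem A

### 4.1 The winding number is proportional to $\mathcal W-4\pi$

**Lemma 4.1.** *For $n\ge5$, the space $\mathcal X$ is path connected and $\pi_1(\mathcal X)\cong\mathbb Z\oplus\mathbb Z/2$.*

*Proof.* The orientation-preserving diffeomorphisms of $\Sigma$ fixing $0,1,\infty$ correspond homeomorphically to the smooth Beltrami coefficients [EE], which form a convex set. The space of all normally framed immersions is the product of $\mathcal X$ with this set.

By the Smale–Hirsch theorem [Hi, EM], the differential is a weak homotopy equivalence from immersions to fibrewise injective bundle maps $T\Sigma\to TS^n$. Adding oriented normal frames on both sides gives fibrations with the same fibres. So $\mathcal X$ is weakly equivalent to the space of orientation-preserving fibrewise isomorphisms $T\Sigma\oplus\mathbb R^k\to TS^n$.

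Since $T\Sigma\oplus\mathbb R^k$ is trivial, this space is equivalent to $\operatorname{Map}(S^2,G)\cong G\times\Omega^2G$, where $G=SO(n+1)$. Finally, $\pi_1G=\mathbb Z/2$, $\pi_2G=0$ and $\pi_3G=\mathbb Z$. ∎

For a smooth loop in $\mathcal X$ with frames $\Theta_\theta$, put $g=\Theta_\theta\Theta_0^{-1}$ and
$$\deg=\int_{S^1\times\Sigma}\operatorname{tr}(g^{-1}dg)^3 .$$
The integrand is the pull-back of a closed form. So $\deg$ is invariant under free homotopy and additive under concatenation.

We compute it for an associated family. Write $g^{-1}dg=\beta+\tau\,d\theta$. On $\Sigma$, the Maurer–Cartan equation reads
$$d\beta=-\beta\wedge\beta,\qquad \partial_\theta\beta=d\tau+[\beta,\tau].$$
Integration by parts gives $\int_\Sigma\operatorname{tr}(\beta\wedge\partial_\theta\beta)=\int_\Sigma\operatorname{tr}(\tau\,\beta\wedge\beta)$. Apply (2.5) to the pairs $((\lambda-1)\kappa,0)$ and $(i\lambda\kappa,0)$. This yields
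$$\deg=3\int_0^{2\pi}\!\!\int_\Sigma\operatorname{tr}(\beta\wedge\partial_\theta\beta)\,d\theta=48\|\kappa\|^2\int_0^{2\pi}(1-\cos\theta)\,d\theta=24\pi(\mathcal W-4\pi).$$

Both $\deg$ and the winding number of $R_\varphi$ are homomorphisms $H_1(\mathcal X)\to\mathbb R$. The first is nonzero, because non-round Willmore spheres exist. By Lemma 4.1, the second is a multiple of the first. So Proposition 3.1 gives a constant $c_n$, depending only on $n$, such that every Willmore sphere in $S^n$ satisfies
$$2\operatorname{Ind}+\operatorname{Nul}-4k=c_n(\mathcal W-4\pi).\tag{4.1}$$

### 4.2 The constant

For a minimal surface in $S^n$, let $J=\nabla^*\nabla-2-\mathcal S$ be the Jacobi operator of area, where $\mathcal S$ is the Simons operator. From $\mathcal W=\int(1+\frac14|\vec H|^2)$ one obtains Weiner's formula [We]
$$Q(\nu,\nu)=\tfrac12\int J(J+2)\nu\cdot\nu\,d\mu .$$

Take the Veronese immersion $S^2\to S^4\subset S^n$. It has curvature $\frac13$ and $\mathcal W=12\pi$. Its normal bundle in $S^4$ is the homogeneous complex line bundle of degree $\pm4$, and $\mathcal S=\frac23$ on this bundle.

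There $\nabla^*\nabla$ has eigenvalues $(l(l+1)-4)/3$ for $l\ge2$, with real multiplicities $2(2l+1)$. So $J$ has eigenvalues $-2,0,\dots$ with multiplicities $10,14,\dots$. This bundle contributes index $0$ and nullity $24$.

In each of the other $n-4$ normal directions, $J$ has eigenvalues $l(l+1)/3-2=-2,-\frac43,0,\dots$ with multiplicities $1,3,5,\dots$. Each direction contributes index $3$ and nullity $6$.

Hence $2\operatorname{Ind}+\operatorname{Nul}=24+12(n-4)=12k$, and (4.1) gives $c_n=k/\pi$. This proves Theorem A for $n\ge5$.

### 4.3 The cases $n=3,4$

View $f:\Sigma\to S^n$ as a map into $S^N$. By the symmetry $O(N-n)$, its Hessian is the direct sum of the Hessian in $S^n$ and $N-n$ copies of a scalar form that does not depend on $N$. Let $I$ and $I_0$ be the values of $2\operatorname{Ind}+\operatorname{Nul}$ for these two forms. Then
$$I+(N-n)I_0=(N-2)\mathcal W/\pi\qquad\text{for all }N\ge5 .$$
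Hence $I_0=\mathcal W/\pi$ and $I=(n-2)\mathcal W/\pi$. ∎

*Example.* The Borůvka sphere in $S^6$ gives an independent check. It has area $24\pi$, area index 42 and area nullity 36 [BM]. The lowest eigenvalue $-2$ of $J$ has multiplicity 24 [Ej1]. So $\operatorname{Ind}=18$ and $\operatorname{Nul}=60$, and indeed $2\cdot18+60=4\cdot24$.

## 5. Proof of Theorem B

Now let $n\ge3$. Choose the origin off the minimal surface and put $f=X/|X|^2$. Let $\Sigma^\circ=\Sigma\setminus\{p_1,\dots,p_m\}$. The symbols $\perp$ and $d\mu$ refer to $X$, and $L=\Delta^\perp+\mathcal S$ is the linearisation of its mean curvature. When working at one end we write $z$ for $z_i$ and $v$ for $v_i$.

### 5.1 Preliminaries

At an end we have
$$\Phi=\frac vz+\text{const}+cz+O(z^2),\qquad v\cdot v=v\cdot c=0.\tag{5.1}$$
The normal bundle of $X$ extends smoothly over $p_i$, with fibre $N_i=\{\operatorname{Re}v,\operatorname{Im}v\}^\perp$. The function $|z|^2|X|^2$ is smooth and positive there. The field $X^\perp=(\operatorname{Re}(\Phi+z\Phi'))^\perp$ is smooth as well.

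Hence the reflection $e\mapsto e-2(e\cdot X^\perp)f$ is a smooth isometry between the normal bundles of $X$ and $f$ over all of $\Sigma$. The differential of the inversion is $|X|^{-2}$ times this reflection. We use it to identify normal fields of $X$ and $f$.

A field $u$ along $X$ is then of class $H^2$, or smooth, as a field along $f$ exactly when $u/|X|^2$ is so on $\Sigma$. For such a field put
$$\operatorname{ev}(u)=\big((u/|X|^2)(p_i)\big)_i\in\mathbf N:=\bigoplus_iN_i,\qquad\dim\mathbf N=km .$$
We use three facts.

**(a)** If $u'$ is smooth with compact support in $\Sigma^\circ$, then $Q(u,u')=\frac12\int Lu\cdot Lu'\,d\mu$. This follows from Möbius invariance and $\vec H_X=0$.

**(b)** Such fields $u'$ are $H^2$-dense in $\ker\operatorname{ev}$. Indeed, in dimension two a distribution in $H^{-2}$ supported at a point is a multiple of the Dirac mass.

**(c)** If $U$ is a harmonic $\mathbb R^n$-valued function with $U_z\cdot\Phi'=0$, then $LU^\perp=0$. Indeed, $X+tU$ is harmonic, and it is conformal to first order in $t$.

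For a holomorphic germ $\xi$, the principal part of $\xi\Phi'$ has the form $(xz^{-2}+yz^{-1})v$, and every such expression occurs. So near $p_i$ each $F\in\mathcal K$ can be written as $\xi_i\Phi'+G_i$, with $\xi_i$ and $G_i$ holomorphic. The residue condition says that $G_i'(0)\in\mathbb Cv$. After changing $\xi_i$ by a multiple of $z^3$, we obtain
$$F=\xi_i\Phi'+G_i,\qquad G_i'(0)=0.\tag{5.2}$$

Put $u_F=(\operatorname{Re}F)^\perp$. By (c), $Lu_F=0$. Near $p_i$ we have $u_F=(\operatorname{Re}G_i)^\perp$, which is smooth. Define
$$E=\{(u_F(p_i))_i:F\in\mathcal K\}\subset\mathbf N .$$
We show that $\dim E=n+2\delta$ and $\operatorname{Ind}(f)=km-\dim E$.

### 5.2 The dimension of $E$

Let $\Sigma_\varepsilon=\Sigma\setminus\bigcup_i\{|z_i|<\varepsilon\}$. Write $I_1(\varepsilon)\doteq I_2(\varepsilon)$ if $I_1-I_2=C\varepsilon^{-2}+o(1)$ as $\varepsilon\to0$, for some constant $C$.

**Lemma 5.1.** *For $F\in\mathcal K$ we have $\int_{\Sigma_\varepsilon}|u_F|^2d\mu\doteq0$.*

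*Proof.* For a real vector $U$,
$$|U^\perp|^2d\mu=\big(\tfrac12|U|^2|\Phi'|^2-|U\cdot\Phi'|^2\big)dx\,dy.$$
Taking $U=\operatorname{Re}F$ gives
$$4|u_F|^2d\mu=\Big(|F\wedge\Phi'|^2-|F\cdot\Phi'|^2+\operatorname{Re}\big[\big((F\cdot F)\Phi'-2(F\cdot\Phi')F\big)\cdot\overline{\Phi'}\big]\Big)dx\,dy,$$
where $|F\wedge\Phi'|^2=|F|^2|\Phi'|^2-|\bar F\cdot\Phi'|^2$.

The meromorphic forms
$$F\wedge d\Phi,\qquad F\cdot d\Phi,\qquad(F\cdot F)d\Phi-2(F\cdot d\Phi)F,\qquad d\Phi$$
do not change when $F$ is replaced by $G_i$, because $\Phi'\cdot\Phi'=0$. By (5.2) they have at most double poles and no residues. So their components are differentials of rational functions with at most simple poles at the ends.

For two such functions $P_1,P_2$, Stokes' theorem gives
$$\int_{\Sigma_\varepsilon}P_1'\overline{P_2'}\,dx\,dy=\frac{\pi}{\varepsilon^{2}}\sum_i\operatorname{Res}_{p_i}P_1\,\overline{\operatorname{Res}_{p_i}P_2}+O(\varepsilon^2)\doteq0 .\qquad∎$$

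Suppose that $u_F(p_i)=0$ for all $i$. Then $u_F=O(|z|^2)$ by (5.1) and (5.2), while $d\mu=O(|z|^{-4})\,dx\,dy$. So the integral in Lemma 5.1 converges as $\varepsilon\to0$. Its limit must be zero, and $u_F=0$.

If $u_F=0$, then $\operatorname{Re}F=\operatorname{Re}(\eta\Phi')$ for a smooth vector field $\eta\,\partial_z$ on $\Sigma^\circ$. The condition $F'\cdot\Phi'=0$ gives $\eta_{\bar z}=0$. So $F-\eta\Phi'$ is an imaginary constant, and $\eta$ extends holomorphically over the ends. Conversely, all such $F$ have $u_F=0$.

Hence the kernel of $\mathcal K\to E$ has real dimension $6+n$, and
$$\dim E=2(n+3+\delta)-(6+n)=n+2\delta .$$

### 5.3 The upper bound

**Lemma 5.2.** *If $\operatorname{ev}(\nu)\in E$, then $Q(\nu,\nu)\ge0$. Hence $\operatorname{Ind}(f)\le km-\dim E$.*

*Proof.* Let $\operatorname{ev}(\nu)=(e_i)_i$, and choose $F\in\mathcal K$ with $u_F(p_i)=4e_i$. Let $X_i=\operatorname{Re}(v/z+cz+\cdots)$ be the translate of $X$ with no constant term at $p_i$. The field
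$$\nu_i=\big(|X_i|^2e_i-2(e_i\cdot X_i)X_i\big)^\perp$$
comes from a conformal vector field of $S^n$. So it is smooth along $f$ and lies in $\ker Q$. The value of $\nu_i/|X|^2$ at $p_i$ is $e_i$. The conformal transformation law of the mean curvature gives $L\nu_i=4e_i^\perp$.

By (b), we may assume that $\nu$ is smooth on $\Sigma^\circ$ and equals $\nu_i$ near each $p_i$. The operator representing $Q$ then annihilates $\nu$ near the ends. So (a) gives
$$2Q(\nu,\nu)=\int_{\Sigma_\varepsilon}L^2\nu\cdot\nu\,d\mu\qquad\text{for small }\varepsilon .$$

Call a smooth function near $p_i$ *tame* if its Taylor expansion is $c_0+\operatorname{Re}(c_1z^2)+O(|z|^3)$. Products of tame functions are tame. The normal projection is a smooth function of the holomorphic map $z^2\Phi'=-v+O(z^2)$, so it is tame. Hence $u_F$ and $L\nu$ are tame. By (5.1),
$$|z|^2|X_i|^2=\tfrac12|v|^2+\operatorname{Re}\big((\bar v\cdot c)z^2\big)+O(|z|^3),$$
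while $e_i\cdot X_i$ and $X_i^\perp$ are $O(|z|)$. So $|z|^2\nu$ is tame too.

Let $u$ be tame and write $z=re^{i\vartheta}$. Then
$$r(\partial_r\nu\cdot u-\nu\cdot\partial_ru)=Cr^{-2}+\operatorname{Re}(C'e^{2i\vartheta})+O(r).$$
Its integral over $\vartheta$ at $r=\varepsilon$ is $\doteq0$. Green's formula, applied with $u=L\nu$ and with $u=u_F$, therefore gives
$$2Q(\nu,\nu)\doteq\int_{\Sigma_\varepsilon}|L\nu|^2d\mu,\qquad\int_{\Sigma_\varepsilon}L\nu\cdot u_F\,d\mu\doteq0 .$$
With Lemma 5.1 we obtain
$$2Q(\nu,\nu)\doteq\int_{\Sigma_\varepsilon}|L\nu-u_F|^2d\mu.$$
Since $L\nu-u_F=O(|z|^2)$, the right side converges as $\varepsilon\to0$. Thus $2Q(\nu,\nu)=\int|L\nu-u_F|^2d\mu\ge0$. ∎

### 5.4 The lower bound

Let $\mathcal P$ be the space of maps
$$P=\sum_i\Big(\frac{a_i}{z_i}+\frac{t_iv_i}{z_i^2}\Big),\qquad a_i\in\mathbb C^n,\quad a_i\cdot v_i=0,\quad t_i\in\mathbb C.$$

**Lemma 5.3.** *Let $\beta=(\beta_i)\in\mathbf N$ be orthogonal to $E$, and put $\omega_\beta=\sum_i\beta_i\,dz/z_i$. Then there is $P\in\mathcal P$ with $(dP+\omega_\beta)\cdot d\Phi=0$.*

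*Proof.* Constant maps lie in $\mathcal K$. So $\sum\beta_i=0$, and $\omega_\beta$ is holomorphic at $\infty$.

Let $\mathcal Q$ be the space of meromorphic quadratic differentials with at most double poles at the ends and no other poles. By (5.1), both $dP\cdot d\Phi$ and $\omega_\beta\cdot d\Phi$ lie in $\mathcal Q$. Let $\ell$ be a linear functional on $\mathcal Q$ that annihilates $dP\cdot d\Phi$ for all $P\in\mathcal P$. We must show that $\ell(\omega_\beta\cdot d\Phi)=0$.

Elements of $\mathcal Q$ are determined by their principal parts. So $\ell(\sigma)=\sum_i\operatorname{Res}_{p_i}(\xi_i\sigma)$ for some germs $\xi_i\partial_z$ of holomorphic vector fields. Let $F$ be the sum of the principal parts of the $\xi_i\Phi'$, and write $F=\xi_i\Phi'+G_i$ near $p_i$. If $\omega$ is a $\mathbb C^n$-valued meromorphic form with poles only at the ends, the residue theorem for $F\cdot\omega$ gives
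$$\ell(\omega\cdot d\Phi)=-\sum_i\operatorname{Res}_{p_i}(G_i\cdot\omega).$$

Taking $\omega=dP$, we find $G_i'(0)\in\mathbb Cv_i$ and $G_i''(0)\cdot v_i=0$. The first condition says that $F\wedge d\Phi$ has no residues. Together the two conditions show that $F'\cdot\Phi'=G_i'\cdot\Phi'$ is holomorphic at $p_i$. So $dF\cdot d\Phi$ is a holomorphic quadratic differential on $\Sigma$, hence zero. Thus $F\in\mathcal K$.

Finally, $\ell(\omega_\beta\cdot d\Phi)=-\sum_i\beta_i\cdot G_i(0)$. The real and imaginary parts of this sum vanish, because $\beta$ is orthogonal to the elements of $E$ defined by $F$ and $iF$. ∎

Choose $P$ to depend linearly on $\beta\in E^\perp$, and put
$$w_\beta=\Big(\operatorname{Re}P+\sum_i\beta_i\log|z_i|\Big)^\perp .$$
By (c), $Lw_\beta=0$. At an end, $v/z^2+\Phi'$ is holomorphic, so $(\operatorname{Re}(tv/z^2))^\perp$ is smooth. Therefore
$$|z|^2w_\beta=|z|^2\log|z|\;\beta_i^\perp+(\text{a smooth field vanishing at }p_i).$$
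So $w_\beta$ is of class $H^2$ along $f$, and $\operatorname{ev}(w_\beta)=0$. By (a) and (b), $Q(w_\beta,w_\beta)=0$.

If $\beta\ne0$, then $w_\beta$ is not smooth along $f$, so it is not in $\ker Q$. A vector outside $\ker Q$ on which $Q$ vanishes has a nonzero component in the negative eigenspace. So $E^\perp$ injects into that eigenspace, and $\operatorname{Ind}(f)\ge km-\dim E$.

With Lemma 5.2 this gives $\operatorname{Ind}(f)=km-n-2\delta$. Since $\mathcal W=4\pi m$, Theorem A gives
$$\operatorname{Nul}(f)=4km-2\operatorname{Ind}(f)=2km+2n+4\delta .\qquad∎$$

## 6. Proof of Theorem C

**Lemma 6.1.** *Let $n=4$. Suppose that $X$ is not a complex curve for any orthogonal complex structure on $\mathbb R^4$. Then $m\ge4$ and $\delta=0$.*

*Proof.* The Gauss map $[d\Phi]$ has degree $2m-2$. It takes values in the quadric $\mathbb{CP}^1\times\mathbb{CP}^1\subset\mathbb{CP}^3$. If one of its two components were constant, then $\Phi'$ would lie in a fixed isotropic plane and $X$ would be a complex curve. So one component has degree between $1$ and $m-1$.

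Let $r(p)$ be the vanishing order of the differential of the Gauss map at $p$. The Riemann–Hurwitz formula for that component gives
$$\sum_{p\in\Sigma}r(p)\le2m-4.\tag{6.1}$$
In a local coordinate, $\Phi'\wedge\Phi''$ has order $r(p)$ at points of $\Sigma^\circ$ and order $r(p_i)-4$ at the ends. By (5.1), $r(p_i)\ge1$. So (6.1) gives $m\ge4$.

Let $F\in\mathcal K$. The vectors $\Phi',\Phi'',F'$ lie in the three-dimensional space $(\Phi')^\perp$. Hence
$$\Phi'\wedge\Phi''\wedge F'=\gamma\,{*\Phi'},$$
where $*$ is the complex-linear Hodge star and $\gamma\,dz^3$ is a meromorphic cubic differential. It is holomorphic on $\Sigma^\circ$. At an end, (5.2) shows that the left side equals $\Phi'\wedge\Phi''\wedge G_i'$, which has order at least $-2$. So $\gamma$ is holomorphic there too. Thus $\gamma=0$.

It follows that $\Phi'\wedge F'=\eta\,\Phi'\wedge\Phi''$ for a meromorphic vector field $\eta\,\partial_z$. Then $F_1=F-\eta\Phi'$ satisfies $dF_1=\phi\,d\Phi$ for a meromorphic function $\phi$. We estimate the order of $\phi$ at each point, writing $r=r(p)$.

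- Let $p\in\Sigma^\circ$. Then $\eta$ and $F_1$ have order at least $-r$. So $\operatorname{ord}_p\phi\ge0$ if $r=0$, and $\operatorname{ord}_p\phi\ge-r-1$ otherwise. In both cases $\operatorname{ord}_p\phi\ge-2r$.
- Let $p=p_i$. From $\Phi'\wedge G_i'=(\eta-\xi_i)\Phi'\wedge\Phi''$ we get $\operatorname{ord}(\eta-\xi_i)\ge3-r$. So $F_1=G_i-(\eta-\xi_i)\Phi'$ has order at least $1-r$. Hence $\operatorname{ord}_p\phi\ge2$ if $r=1$, and $\operatorname{ord}_p\phi\ge2-r$ if $r\ge2$. In both cases $\operatorname{ord}_p\phi\ge4-2r$.

If $\phi\not\equiv0$, then (6.1) gives
$$0=\sum_p\operatorname{ord}_p\phi\ge4m-2(2m-4)=8,$$
a contradiction. So $F_1$ is constant. Since $F$ has at most double poles at the ends and $d\Phi$ has no zeros, $\eta$ is holomorphic. Thus $F$ is trivial. ∎

We use the following classification of Montiel [Mo]; see also [Ej2]. A Willmore sphere in $S^4$ is either a twistor sphere, or it is Möbius equivalent to an inverted minimal sphere in $\mathbb R^4$ with embedded planar ends. Such a minimal sphere gives a twistor sphere exactly when it is a complex curve. Twistor spheres minimise $\mathcal W$ in their regular homotopy classes.

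A twistor sphere therefore has index $0$, and Theorem A gives nullity $8m$. In every other case, Lemma 6.1 and Theorem B give index $2m-4\ge4$ and nullity $4m+8$.

A non-planar minimal surface in $\mathbb R^3\subset\mathbb R^4$ is not a complex curve. The number $\delta$ does not change when the ambient dimension is increased. So $\delta=0$ in $\mathbb R^3$. Bryant's classification and Theorem B give index $m-3$ and nullity $2m+6$. ∎

**Corollary 6.2.** *A Willmore immersion $f:\mathbb{RP}^2\to S^4$ is stable if its double cover is a twistor sphere. Otherwise its index is $\mathcal W(f)/2\pi-4$.*

*Proof.* The first statement is immediate. In the second case the double cover has $m=\mathcal W(f)/2\pi$ ends and $\delta=0$. By Lemma 5.2 and Theorem B, $\operatorname{ev}$ induces an isomorphism from its negative eigenspace onto $\mathbf N/E$. This isomorphism commutes with the deck involution. The involution permutes the ends freely and acts trivially on $E\cong\mathbb R^4$. So the invariant part of $\mathbf N/E$ has dimension $m-4$. ∎

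*Remark.* The term $\delta$ cannot be omitted from Theorem B. For a complex curve in $\mathbb C^2$, Theorems B and C give $\delta=m-2$. Its inversion therefore has index $(n-4)(m-1)$ in $\mathbb R^n$.

## References

- [AB] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).
- [AtB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Philos. Trans. Roy. Soc. London A 308 (1983).
- [BM] G. Ball, J. Madnick, *The second variation of 2-spheres in the 2n-sphere*, arXiv:2609.17887.
- [Br] R. Bryant, *A duality theorem for Willmore surfaces*, J. Differential Geom. 20 (1984).
- [BPP] F. Burstall, F. Pedit, U. Pinkall, *Schwarzian derivatives and flows of surfaces*, Contemp. Math. 308 (2002).
- [EE] C. Earle, J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).
- [ES] C. Earle, A. Schatz, *Teichmüller theory for surfaces with boundary*, J. Differential Geom. 4 (1970).
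- [Ej1] N. Ejiri, *The index of minimal immersions of $S^2$ into $S^{2n}$*, Math. Z. 184 (1983).
- [Ej2] N. Ejiri, *Willmore surfaces with a duality in $S^N(1)$*, Proc. London Math. Soc. 57 (1988).
- [EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-principle*, AMS, 2002.
- [HKM] J. Hirsch, R. Kusner, E. Mäder-Baumdicker, *Geometry of complete minimal surfaces at infinity and the Willmore index of their inversions*, arXiv:2110.14367.
- [HM] J. Hirsch, E. Mäder-Baumdicker, *On the Index of Willmore spheres*, arXiv:1905.04185.
- [Hi] M. W. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959).
- [MPW] X. Ma, F. Pedit, P. Wang, *Classification of Willmore 2-spheres in $S^n$*, arXiv:2512.00540.
- [MWW] X. Ma, C. Wang, P. Wang, *Classification of Willmore 2-spheres in the 5-dimensional sphere*, arXiv:1409.2427.
- [Mi1] A. Michelat, *Morse index of Willmore spheres in $S^3$*, arXiv:1603.09269.
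- [Mi2] A. Michelat, *On the Morse index of branched Willmore spheres in 3-space*, arXiv:1905.05742.
- [Mo] S. Montiel, *Willmore two-spheres in the four-sphere*, Trans. Amer. Math. Soc. 352 (2000).
- [OS] A. Ostrowski, H. Schneider, *Some theorems on the inertia of general matrices*, J. Math. Anal. Appl. 4 (1962).
- [Pa] R. Palais, *On the homotopy type of certain groups of operators*, Topology 3 (1965).
- [Va] G. Valli, *On the energy spectrum of harmonic 2-spheres in unitary groups*, Topology 27 (1988).
- [We] J. Weiner, *On a problem of Chen, Willmore, et al.*, Indiana Univ. Math. J. 27 (1978).
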